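\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Oo}{\mathcal O}
\newcommand{\sA}{\mathcal A}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sI}{\mathcal I}
\newcommand{\sM}{\mathcal M}
\newcommand{\sP}{\mathcal P}
\newcommand{\sT}{\mathcal T}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\ft}{\mathfrak t}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\Pb}{\mathbb P}
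\newcommand{\Q}{\mathbb Q}
\newcommand{\MdR}{M_{dR}}
\newcommand{\MDol}{M_{Dol}}
\newcommand{\MHod}{M_{Hod}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}

\title[Density of $F$-isocrystals]{Flat connections and $F$-isocrystals:\\ density at every place of good reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective scheme over the integers of a $p$-adic field with uniformizer $\pi$, and let $G$ be a reductive group. We determine the Zariski closure of the $F$-isocrystals in the moduli space of flat $G$-connections on the generic fibre. It is the union of those irreducible components which contain a connection with generic radius of convergence greater than $|\pi|$. Nothing is assumed about $p$, the ramification, or the dimension of the component. For components of dimension zero and large unramified primes, this is the theorem of Esnault and Groechenig that rigid connections are $F$-isocrystals. We show by a degree count that Frobenius permutes the components. We then produce periodic points from traces of compact operators on coherent cohomology in the middle degree.
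\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Simpson conjectured that an irreducible flat connection with torsion determinant on a smooth projective complex variety is of geometric origin if it is \emph{rigid}, that is, isolated in its moduli space. Connections of geometric origin have Frobenius structures at almost all primes. Esnault and Groechenig proved that rigid connections have them as well \cite[Theorem 1.6]{EG20}. In this article we remove both the rigidity assumption and the restriction on the prime.

Let $K$ be a finite extension of $\Q_p$, with ring of integers $O$, uniformizer $\pi$ and residue field $k$ of order $q=p^a$. Let $X$ be a smooth projective $O$-scheme with geometrically connected fibres. A \emph{connection} is a vector bundle with an integrable connection on $X_{\bar K}$.

\begin{definition}
The \emph{radius} $R(E)$ of a connection $E$ is the supremum of the numbers $\rho\le 1$ such that $|\nabla^i(e)/i!|\,\rho^{|i|}\to 0$ for all sections $e$. Here we work on a formal affine open of $X$ with \'etale coordinates, the choice of which does not matter.
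\end{definition}

Let $F$ be the $q$-Frobenius of $X_k$. If $R(E)>|\pi|$, Taylor's formula identifies the pullbacks of $E$ along any two local $O$-linear lifts of $F$. These pullbacks glue to a connection $F^*E$, of radius $R(E)^{1/q}$.

\begin{definition}
A connection $E$ is an \emph{$F$-isocrystal} if $R(E)>|\pi|$ and $(F^*)^fE\simeq E$ for some $f>0$.
\end{definition}

Then $R(E)=1$, so that $E$ is a convergent $F^f$-isocrystal on $X_k$ with coefficients in $\bar K$. Let $G$ be a reductive group over $\bar K$, not necessarily connected. The radius of a flat $G$-connection is the radius of the connection attached to a faithful representation, and the second definition applies unchanged. Points of Simpson's moduli space $\MdR(X_{\bar K},G)$ are represented by semisimple connections.

\begin{theorem}[Density]\label{thm:main}
For an irreducible component $Z$ of $\MdR(X_{\bar K},G)$ the following are equivalent.
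\begin{enumerate}
\item[(a)] $Z$ contains a connection of radius $>|\pi|$.
\item[(b)] $Z$ contains an $F$-isocrystal.
\item[(c)] The $F$-isocrystals are Zariski dense in $Z$.
\end{enumerate}
\end{theorem}

Condition (a) only asks that Frobenius pullback be defined at one point of $Z$. Components which violate it exist, see Subsection \ref{ss:ex}. A connection with a $\nabla$-stable lattice has radius $\ge|p|^{1/(p-1)}$, and the inequality is strict if the reduction has nilpotent $p$-curvature. This gives the following criterion.

\begin{corollary}[Integral connections]\label{cor:int}
Let $e$ be the absolute ramification index of $K$, and assume that $Z$ contains a connection with a $\nabla$-stable lattice. If $e<p-1$, or if $e=p-1$ and the reduction has nilpotent $p$-curvature, then the $F$-isocrystals are Zariski dense in $Z$.
\end{corollary}

Take $G=\{g\in GL_r:(\det g)^n=1\}$, let $K$ be unramified with $p$ odd, and let $Z$ be a point. Since a rigid complex connection spreads out, we recover \cite[Theorem 1.6]{EG20}, and with it the nilpotency of the $p$-curvature \cite[Theorem 1.4]{EG20}.

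The closest earlier results are the following.
\begin{enumerate}
\item Esnault and Groechenig \cite{EG25}, following de Jong and Esnault, proved a purely local theorem for rigid connections defined over $W(k)$ with $p$ odd. Its statement on Frobenius structures, for projective $X$, is contained in Corollary \ref{cor:int}. Their work also treats open varieties and Fontaine--Laffaille structures, which we do not.
\item Abe and Yu \cite{AY26}, carrying out a proposal of Deligne \cite{Del15}, realize $F^*$ as an analytic self-map of a domain in $\MdR$. They prove that its periodic points are non-degenerate and express their number by a Lefschetz formula. Parts (a) and (d) of Proposition \ref{prop:phi} are versions of their results. We include proofs of the statements we need.
\item On the Betti side, de Jong and Esnault \cite{dJE24} use a method of Drinfeld \cite{Dri01} to show that weakly arithmetic local systems are dense, with $\ell$ and $p$ allowed to vary. Esnault and Kerz \cite{EK22} formulated a density conjecture for $\ell$-adic deformation spaces. Theorem \ref{thm:main} is a crystalline counterpart. The method of lifting residual points does not apply to it, since all $F$-isocrystals reduce to the locus of nilpotent $p$-curvature.
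\end{enumerate}

The proof has three parts. Section \ref{sec:cd} shows that a component has even dimension $2d$, that its coherent cohomology vanishes above degree $d$, and that the cohomology of its proper closed subvarieties vanishes in degree $d$ too. Section \ref{sec:dyn} deduces that a compact polarized endomorphism of a large domain in such a variety has dense periodic points. For projective varieties the analogous statement is due to Fakhruddin \cite{Fak03}, whose proof relies on Hrushovski's theorem. Ours uses an elementary substitute for the Woods Hole formula. Sections \ref{sec:level}--\ref{sec:proof} show that Frobenius permutes the components. The count of rigid points in \cite{EG20} is replaced there by a count of degrees.

\medskip
{\bf Conventions.} We freely replace $K$ by a finite extension. In doing so we keep the real number $|\pi|$, the integer $q$, and the endomorphism $F$, extended linearly. The current uniformizer is denoted by $\varpi$. Rigid spaces are separated, and are viewed as adic or Berkovich spaces when convenient.

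\section{Preliminaries}

We fix notation for formal models, recall the facts on moduli spaces which are used later, and prove a finiteness lemma for $\G_m$-actions.

\subsection{Formal models}\label{ss:models}
A \emph{model} of a quasi-compact rigid space $Y$ is a flat formal $O$-scheme $\fY$, topologically of finite type, with generic fibre $Y$. Its special fibre is written $\bar Y$. If a coherent sheaf $\mathcal G$ on $\fY$ is killed by a power of $\varpi$, then
\begin{equation}\label{eq:herbrand}
[\mathcal G\otimes^L_Ok]=0
\end{equation}
in the Grothendieck group of coherent sheaves on its support. Hence, for an $O$-flat coherent sheaf $\sF$, the class of $\sF\otimes k$ depends only on the generic fibre of $\sF$, and its formation commutes with proper direct images.

\subsection{Recollection on moduli spaces}\label{ss:moduli}
Let $X$ be smooth, connected and projective over $\C$. Let $G\subset GL_r$ be reductive, and let $C\subset X$ be a smooth complete intersection curve. We use the following results of Simpson.
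\begin{enumerate}
\item[(M1)] The space $\MdR(X,G)$ is analytically isomorphic to the affine variety $M_B(X,G)$, and homeomorphic to $\MDol(X,G)$. For each of the three spaces, the map to the corresponding space for $(C,GL_r)$ is finite \cite[II, \S\S7, 9]{Sim94}.
\item[(M2)] The space $\MHod(X,G)$ of $\lambda$-connections has a $\G_m$-action and a function $\lambda$ of weight one, with fibres $\MDol$ at $0$ and $\MdR$ at $1$. The map $\lambda$ is \'etale locally a product, and $\lim_{s\to0}sx$ exists for every point $x$ \cite[Theorem 9.1, Corollary 10.2]{Sim97}.
\end{enumerate}

Now let $C/O$ be a smooth projective curve of genus $\ge2$ with a section. Put $\sM=\MHod(C/O,GL_r)$ and $M=\MdR(C_K,GL_r)$.
\begin{enumerate}
\item[(M3)] The variety $M$ and its framed version are normal and geometrically irreducible \cite[II, \S11]{Sim94}.
\item[(M4)] The scheme $\sM$ is a quasi-projective GIT quotient of a parameter scheme by a general linear group. Its formation commutes with base change up to a finite universal homeomorphism. The Hitchin map $h$ on semistable Higgs bundles is proper, the limits $\lim_{s\to0}sx$ exist, and Langton's semistable reduction theorem holds for $\lambda$-connections \cite[Theorem 1.1, \S3.5, \S5]{Lan14}.
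\end{enumerate}
The GIT polarization is a $\G_m$-equivariant ample line bundle $\Theta$ on $\sM$. On a family $E$ it is $\det R\Gamma(C,E\otimes v)^{-1}$, for a class $v\in K_0(C)$ of positive rank with $\chi(v)=0$. The class $F_*v-qv\in K_0(C_k)$ has rank and degree zero. It is torsion because $k$ is finite. Replacing $\Theta$ by a power, we assume
\begin{equation}\label{eq:v}
F_*v=qv\quad\text{in }K_0(C_k).
\end{equation}
Dividing $p$-connections by $p$, we identify $M$ with the fibre $\lambda=p$ of $\sM_K$. Let $\sM_p$ be the normalization of its closure in $\sM$.

\begin{lemma}\label{lem:cover}
There is a projective surjection $\sP\to\sM_p$, with $\sP$ integral and with geometrically integral generic fibre, which is induced by a family of semistable $p$-connections on $C\times\sP$.
\end{lemma}

\begin{proof}
Let $Q$ be the parameter scheme for $\lambda=p$, with its action of $GL_N$. Let $Q'\to Q$ be the total space of the universal bundle along the section of $C$. The centre acts on its fibres by scaling, so $Q'$ and $Q$ have the same quotient. Now linearize by a determinant character, as in \cite{Kin94}. One-parameter subgroups with a limit in $Q$ correspond to filtrations by subobjects of degree zero. By the Hilbert--Mumford criterion, a pair $(E,e)$ is semistable if and only if $e$ lies in no proper subobject of degree zero, and it is then stable. Such pairs have no automorphisms. Their quotient therefore carries a universal family. It is projective over $Q/\!/GL_N$, and it is a $\Pb^{r-1}$-bundle over the stable locus. Take for $\sP$ the normalization of its component which dominates $M$.
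\end{proof}

\subsection{Weights on cohomology}
Statements of the following kind are known, compare \cite{HLP23}.

\begin{lemma}\label{lem:weights}
Let $\sT$ be a quasi-projective scheme over a field or over $O$, with a $\G_m$-action and an equivariant ample line bundle $\Theta$. Assume that the fixed locus is proper and that all limits $\lim_{s\to0}sx$ exist. Let $\sF$ be an equivariant coherent sheaf.
\begin{enumerate}
\item[(a)] The graded modules $H^i(\sT,\sF)$ are bounded below and have finitely generated pieces.
\item[(b)] Let $\lambda$ be a function of weight one whose zero locus in the closed fibre is proper over an affine scheme. Then $H^i(\sT,\sF\otimes\Theta^n)=0$ for $i>0$ and $n\gg0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Embed $\sT$ equivariantly in a projective space, with closure $\sT'$, and extend $\sF$. Stratify the projective space by the attracting sets $S_j$ of the components $P_j$ of its fixed locus. By assumption, $\sT\cap S_j$ is open and closed in $\sT'\cap S_j$. It thus suffices to treat local cohomology along $S_j$ in projective space. The union of the standard charts meeting $P_j$ is a vector bundle over $P_j$, in which $S_j$ is cut out by the coordinates of negative weight. So the local cohomology of the structure sheaf has only non-negative weights, with weight spaces coherent on $P_j$. Graded free resolutions give (a).

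For (b), apply Serre vanishing to the Koszul homology of $\sF$ with respect to $\lambda$, or to $(\lambda,\varpi)$. Then apply the graded Nakayama lemma to the highest non-zero cohomology group.
\end{proof}

In particular, sections of a high power of $\Theta$ on an invariant closed subscheme of $\sM$ lift to $\sM$.

\section{The cohomological dimension of a component}\label{sec:cd}

This section is devoted to the geometry of a component in characteristic zero. We work over $\C$. Theorem \ref{thm:cd} descends to fields of definition by flat base change.

Let $\tilde Z$ be an irreducible component of $\MdR(X,G)$, of dimension $z$, and let $Z$ be its image in $M=\MdR(C,GL_r)$. Let $\sZ$ be the closure of $\G_m\cdot\tilde Z$ in $\MHod(X,G)$. By (M2), its fibre $\sZ_0$ at $\lambda=0$ is a union of $z$-dimensional components of $\MDol(X,G)$. By (M1), the pullback of $\Theta$ to $\sZ$ is ample, and the Hitchin map of $C$ induces a proper map $h\colon\sZ_0\to B$. Thus Lemma \ref{lem:weights} applies to $\sZ$.

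\subsection{The Hitchin map}
We use twice that a Stein space has no rational cohomology above its complex dimension \cite{Nar67}. For results close to the next proposition, see \cite{Ara02}.

\begin{proposition}\label{prop:half}
The dimension $z$ is even, say $z=2d$. The image $h(\sZ_0)$ has dimension $d$, and all fibres of $h|_{\sZ_0}$ have dimension at most $d$.
\end{proposition}

\begin{proof}
The union of the $z$-dimensional components of a variety is the closure of the set of points with a neighbourhood homeomorphic to $\mathbb R^{2z}$. By (M1), this union in $\MDol(X,G)$ is homeomorphic to an affine variety of dimension $z$. Hence $c_1(\Theta)^j$ vanishes on $\sZ_0$ for $2j>z$. The fibres of $h$ are projective, so they have dimension $\le z/2$.

Let $V$ be a component of $\sZ_0$, and put $e=\dim h(V)$. It remains to show that the general fibre of $h|_V$ has dimension $\ge e$. Choose a family of $G$-Higgs bundles over a smooth variety $T$ of dimension $e$, representing general points of $V$, such that $T\to B$ has injective differential. We shrink $T$ as needed.

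Let $\ft$ be a Cartan subalgebra, and let $W=N_G(\ft)/Z_G(\ft)$. The components of the Higgs field $\theta$ at a point commute. Their semisimple parts can therefore be conjugated simultaneously into $\ft$, uniquely up to $W$. For $t\in T$ this defines a closed subvariety $\Sigma_t\subset\ft\otimes T^*X$, finite over $X$, with a tautological $\ft$-valued $1$-form $\alpha$. Let $C_t$ be the normalization of $\Sigma_t\times_XC$. The images $I_t$ of
$$H^1(\Sigma_t,\ft)^W\to H^1(C_t,\ft)$$
form a local system on $T$, defined over $\Q$. The form $\alpha$ gives compatible holomorphic forms on a smooth proper hypercovering of $\Sigma_t$. Hence $[\alpha]\in I_t$, by \cite[\S8]{Del74}.

The Gau\ss--Manin derivative of $[\alpha]$ along a tangent vector of $T$ is represented by a contraction of $d\alpha$. This is a holomorphic form $\dot\alpha$ on $C_t$. Away from the branch points it is the derivative of the eigenvalues of $\theta|_C$, so it is non-zero if the tangent vector is. The complex conjugates of the forms $\dot\alpha$ thus span an $e$-dimensional subspace of $I_t$, of type $(0,1)$. Lift it to an $e$-dimensional subspace $N\subset H^1(\Sigma_t,\ft)^W$.

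We have $H^1(\Sigma_t,\ft)^W=H^1(X,\mathfrak z)$, where $\mathfrak z$ is the sheaf of $W$-equivariant locally constant maps $\Sigma_t\to\ft$. Near a point $x\in X$, the Higgs bundle reduces to the centralizer of a point $\xi\in\Sigma_t$ above $x$, and the stalk $\mathfrak z_x=\ft^{W_\xi}$ is central there. So $\mathfrak z$ acts on the Higgs bundle through the exponential map. Twisting by cocycles gives a holomorphic germ from $(N,0)$ to the fibre of $h|_V$.

We claim that this germ is finite. Fix a component of $C_t$ and a weight $\chi$ of $G\subset GL_r$. On this component, consider the subbundle on which $\theta$ has generalized eigenvalue $\chi(\alpha)$. Its determinant depends on the moduli point only up to divisors supported where eigenvalues collide, hence up to countably many possibilities. Twisting by $\eta\in N$ changes it by the exponential of $\sum\chi'(\eta)\in H^1(C_t,\Oo)$. The sum is over the weights $\chi'$ with $\chi'(\alpha)=\chi(\alpha)$ on this component. As $t$ is general, these satisfy $\chi'(\dot\alpha)=\chi(\dot\alpha)$, so the sum is a positive multiple of $\chi(\eta)$. If $\eta\ne0$, it is non-zero for some component and some $\chi$. This proves the claim.
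\end{proof}

\begin{lemma}\label{lem:stein}
Let $T\subset\tilde Z$ be an integral closed subvariety, and let $\sT\subset\sZ$ be the closure of $\G_m\cdot T$. Then $\dim T\le2\dim h(\sT_0)$.
\end{lemma}

\begin{proof}
Put $e=\dim h(\sT_0)$ and $j=\dim T-e$. Compose $h$ with a finite map $h(\sT_0)\to\A^e$, and let $\gamma\in H^{2e}_c(\sT_0,\Q)$ be the pullback of the class of a point. Then $\gamma\, c_1(\Theta)^j$ has positive degree on the cycle $[\sT_0]$. The class $\gamma$ extends to a section of $R^{2e}\lambda_!\Q$ near $0$, and the trace map of the flat morphism $\lambda\colon\sT\to\A^1$ commutes with base change. So $c_1(\Theta)^j\neq0$ on the nearby fibres. These are isomorphic to the Stein space $T$, whence $2j\le\dim T$.
\end{proof}

\subsection{Vanishing in the middle degree}

\begin{theorem}\label{thm:cd}
The following hold once $\Theta$ is replaced by any sufficiently high power.
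\begin{enumerate}
\item[(a)] Let $\sF$ be coherent on $Z$. Then $H^i(Z,\sF)=0$ for $i>d$. If the support of $\sF$ is not all of $Z$, then also $H^d(Z,\sF)=0$.
\item[(b)] For every $n$ there are finitely many $u_i\in H^d(Z,\Theta^{-n})$ such that $H^d(Z,\Theta^{1-n})=\sum_iH^0(Z,\Theta)u_i$.
\item[(c)] The homogeneous sections of $\Theta$ on $\sM$ of weight $\le w$ span a subspace of dimension $O(w^d)$ in $H^0(Z,\Theta)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first work on $\tilde Z$. A coherent sheaf on $\tilde Z$ extends to an equivariant sheaf $\sF$ on $\sZ$ without $\lambda$-torsion, and its cohomology is $H^i(\sZ,\sF)/(\lambda-1)$. Put $\sF_0=\sF/\lambda$. Lemma \ref{lem:weights} gives
\begin{equation}\label{eq:growth}
\dim H^i(\sZ,\sF)_w\le\sum_{w'\le w}\dim H^i(\sZ_0,\sF_0)_{w'}.
\end{equation}
Together with Proposition \ref{prop:half}, this yields (c) and the vanishing for $i>d$.

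It follows that $H^d(\sZ,\sF)/\lambda=H^d(\sZ_0,\sF_0)$, which is a finite $\Oo(B)$-module. Lift homogeneous generators to classes $u_i$. The sections of $\Theta$ on $\MDol(C,GL_r)$ form an $\Oo(B)$-module, generate $\Theta$, and lift to $\sM$. Since $H^d$ is right exact on $\sZ_0$, the equality
\begin{equation}\label{eq:fg}
H^d(\sZ,\sF\otimes\Theta)=\sum_iH^0(\sM,\Theta)u_i
\end{equation}
holds modulo $\lambda$. Both sides are bounded below, so it holds.

Next let $T\subset\tilde Z$ be a minimal closed subscheme on which $H^d$ is not the zero functor. It is integral. We show that $\dim T\ge2d$, by a growth argument modelled on the usual proof of Bernstein's inequality. Let $\sT$ be as in Lemma \ref{lem:stein}, and put $e=\dim h(\sT_0)$. For this step we may assume that sections of $\Theta$ lift from $\sT_0$ to $\sT$. Then $\dim H^0(\sT,\Theta)_w$ grows like $w^e$.

By right exactness, $H^d(T,\Theta^{-n})\ne0$ for some $n$. By minimality, every non-zero $s\in H^0(T,\Theta)$ maps $H^d(T,\Theta^{-n-1})$ onto this group. Apply \eqref{eq:fg} to $\sF=\Theta^{-n-2}|_{\sT}$. No non-zero $s$ kills all the resulting classes $u_i$. So $s\mapsto(su_i)_i$ embeds $H^0(\sT,\Theta)$ in a finite sum of shifts of $H^d(\sT,\Theta^{-n-1})$. On $\sT_0$, the sheaves $R^dh_*$ have support of dimension $\le\dim T-d$. By \eqref{eq:growth} we obtain $e\le\dim T-d$. Lemma \ref{lem:stein} now gives $\dim T\ge2d$. This proves (a) for $\tilde Z$.

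Cohomological dimension is invariant under finite surjections, so (a) holds for $Z$. Let $\nu\colon\tilde Z\to Z$ be the projection, and choose a generically surjective map $\nu_*\mathcal G\to\Oo_Z$ with $\mathcal G$ coherent. By (a), all its twists are surjective on $H^d$. So (b) follows from \eqref{eq:fg}.
\end{proof}

\section{A criterion for density of periodic points}\label{sec:dyn}

The aim of this section is to convert Theorem \ref{thm:cd} into periodic points. Let $Z$ be an integral quasi-projective $K$-variety of dimension $2d>0$, with an ample line bundle $\Theta$ whose high powers satisfy Theorem \ref{thm:cd}(a) and (b). Let $Y$ be a non-empty rigid space of pure dimension $2d$ which is closed in a quasi-compact open subspace of $Z^{\an}$. Let $\fY$ be a model of $Y$.

\begin{theorem}\label{thm:dyn}
Let $\varphi\colon Y\to Y$ be a morphism and $q\ge2$ an integer. Assume:
\begin{enumerate}
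\item $\bar Y$ has a proper morphism to an affine space, with image of dimension $\le d$, and $\Theta$ has a model $\sA$ on $\fY$ with ample reduction $\bar\sA$;
\item for all $s\ge1$, the line bundle $\varphi^{s*}\Theta$ has a model on $\fY$ with reduction $\bar\sA^{q^s}$;
\item $\varphi(Y)$ is covered by finitely many affinoids $V_i$, each relatively compact in an affinoid $V_i'\subset Y$;
\item the fixed point scheme of every $\varphi^s$ is finite and reduced.
\end{enumerate}
Then the periodic points of $\varphi$ are Zariski dense in $Z$.
\end{theorem}

We replace $\Theta$ by a power, so that $\bar\sA^j$ is globally generated and acyclic for all $j>0$. We also arrange that there are finitely many $x_i\in H^0(Z,\Theta)$ which define an immersion into projective space and have affine non-vanishing loci. For a line bundle $N$ on $Y$, let $\hat H^d(Y,N)$ be the separated quotient of $H^d(Y,N)$. It is a Banach space.

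\subsection{Algebraic classes}

\begin{lemma}\label{lem:bc}
Let $g\colon U\to Z^{\an}$ be a morphism with $U$ quasi-compact. Let $N$ be a line bundle on $U$ such that $N\otimes g^*\Theta^j$ is acyclic for $j\gg0$. Then $H^i(U,N)=0$ for $i>d$. If $N\otimes g^*\Theta^j$ is acyclic for all $j\ge-d$, then
$$H^0(U,N)\otimes H^d(Z,\Theta^{-n})\to H^d(U,N\otimes g^*\Theta^{-n})$$
is surjective for all $n$.
\end{lemma}

\begin{proof}
The graded module $\bigoplus_jH^0(U,N\otimes g^*\Theta^j)$ defines a quasi-coherent sheaf $N^\natural$ on $Z$. Inverting products of the $x_i$ gives a \v Cech resolution of $N$. Its terms are filtered colimits of acyclic sheaves, hence acyclic, and its global sections form the \v Cech complex of $N^\natural$. So $H^i(U,N\otimes g^*\Theta^{-n})=H^i(Z,N^\natural\otimes\Theta^{-n})$, which gives the vanishing. Under the second assumption, the Koszul complex of the $g^*x_i$ shows that the part $j\ge0$ of the module is generated in degree zero. Thus $H^0(U,N)\otimes\Oo_Z\to N^\natural$ is surjective, and $H^d(Z,-)$ is right exact.
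\end{proof}

\begin{lemma}\label{lem:nonzero}
Assume (1). Then the image of $\bar Y$ has dimension exactly $d$. For $n\gg0$, the map $H^d(Z,\Theta^{-n})\to\hat H^d(Y,\Theta^{-n})$ is non-zero.
\end{lemma}

\begin{proof}
Let $e$ be the dimension of the image, and put $j=2d-e\ge d$. Noether normalization gives a proper surjection $g\colon\bar Y\to\A^e$. Let $\fY^\circ\subset\fY$ be the preimage of a dense affine open over which the fibres have dimension $j$. Put $H_n=H^j(\fY^\circ,\sA^{-n})$. As $j$ is the top degree, $H_n/\varpi^s=H^j(\fY^\circ,\sA^{-n}/\varpi^s)$.

We first show that, for $n\gg0$, no power of $\varpi$ kills $H_n$. The functions $g_i^{Q}$, with $Q$ a large power of $p$, lift canonically to $\fY/\varpi^s$ and make it proper over $\A^e_{O/\varpi^s}$. For a coherent sheaf on $\fY/\varpi^s$, let $l^i$ be $Q^{-e}$ times the length of its $i$-th direct image at the generic point. This number does not depend on $Q$. The numbers $h^i=l^i(\bar\sA^{-n})$ are the dimensions of the cohomology groups on the generic fibre of $g$. So $h^j$ grows like $n^j$, while $h^{j-1}=O(n^{j-1})$. The long exact sequences give
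$$l^j(\sA^{-n}/\varpi^s)\ge s\,(h^j-h^{j-1}),$$
which is unbounded in $s$. It would be bounded if a power of $\varpi$ killed $H_n$.

Suppose now that the separated quotient of $H_{n+1}[1/p]$ vanishes. Then the torsion of $H_{n+1}$ maps onto $H_{n+1}/\varpi$. Choose finitely many torsion classes $u_i$ which generate this quotient as a module over the functions on the base. By right exactness, $\sum_iH^0(\fY^\circ,\sA)u_i=H_n$ holds modulo $\varpi$. By successive approximation of cocycles it holds exactly. So a power of $\varpi$ kills $H_n$, a contradiction.

Thus $H^j(Y^\circ,\Theta^{-n})$ has a non-zero separated quotient for $n\gg0$. Lemma \ref{lem:bc} forces $j=d$. Applied with $N=\Theta^{d+1}$, it shows that some class in $H^d(Z,\Theta^{-n})$ is non-zero in $\hat H^d(Y^\circ,\Theta^{-n})$. This class is non-zero in $\hat H^d(Y,\Theta^{-n})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dyn}}
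Give $\varphi^{s*}\Theta$ the degree $q^s$. By (2), a tensor product of such bundles and their inverses is acyclic on $Y$ if its degree is positive. By (3), the map $\varphi^*\colon\hat H^d(Y,N)\to\hat H^d(Y,\varphi^*N)$ is compact for every line bundle $N$, since it factors through the restriction of \v Cech cocycles from the $V_i'$ to the $V_i$. We use the traces and Fredholm determinants of \cite{Ser62}.

Let $n>6d+3$ and $L=\Theta^{-n}$. A section $\sigma$ of $L_s=L\otimes\varphi^{s*}L^{-1}$ defines a compact operator $T_\sigma(u)=\sigma\cdot\varphi^{s*}u$ on $\hat H^d(Y,L)$.

\begin{lemma}\label{lem:trace}
If $\sigma$ vanishes at the fixed points of $\varphi^s$, then $\Tr T_\sigma=0$.
\end{lemma}

\begin{proof}
The fixed point scheme is cut out by the sections $g_{ij}=x_i\,\varphi^{s*}x_j-x_j\,\varphi^{s*}x_i$ of $N=\Theta\otimes\varphi^{s*}\Theta$. By (4), $\sigma$ lies in its ideal, and the Koszul complex of the $g_{ij}$ is exact outside a finite set. The bundles $L_s\otimes N^{-i}$ with $i\le2d+1$ have positive degree, so they are acyclic. Chasing through the Koszul complex gives $\sigma=\sum\tau_{ij}g_{ij}$ with global sections $\tau_{ij}$.

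A section $\tau$ of $L_s\otimes N^{-1}$ defines a compact operator $T_\tau$ from $\hat H^d(Y,L\otimes\Theta)$ to $\hat H^d(Y,L\otimes\Theta^{-1})$, and $T_{\tau g_{ij}}=x_iT_\tau x_j-x_jT_\tau x_i$. Both terms have the same trace as $T_\tau x_ix_j$.
\end{proof}

Suppose that a non-zero section $f\in H^0(Z,\Theta^c)$ vanishes at all periodic points. Take $n$ large, and take classes $u_1,\dots,u_m\in H^d(Z,L)$ as in Theorem \ref{thm:cd}(b). By Lemma \ref{lem:nonzero} we may assume that one of them is non-zero in $\hat H^d(Y,L)$. Theorem \ref{thm:cd}(a), applied to the divisor of $f$, gives $u_i=fu_i'$ with $u_i'\in H^d(Z,\Theta^{-n-c})$.

The bundle $N=\Theta^{-n-c}\otimes\varphi^*\Theta^{n-1}$ has degree $>dq$. Lemma \ref{lem:bc}, applied to $\varphi\colon Y\to Z^{\an}$, gives
$$H^d(Y,\Theta^{-n-c})=H^0(Y,N)\cdot\varphi^*H^d(Z,\Theta^{1-n})=\sum_jH^0(Y,N\otimes\varphi^*\Theta)\cdot\varphi^*u_j.$$
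Expanding the $u'_i$, we find sections $\sigma_{ij}$ with
$$u_i=\sum_jf\sigma_{ij}\cdot\varphi^*u_j\quad\text{on }Y.$$
So the compact operator $\mathbf T=(T_{f\sigma_{ij}})$ on $\hat H^d(Y,L)^m$ has the eigenvalue $1$. On the other hand, every entry of $\mathbf T^s$ is of the form $T_\sigma$ with $\sigma$ divisible by $f$. By Lemma \ref{lem:trace}, $\Tr\mathbf T^s=0$ for all $s\ge1$. The Fredholm determinant of $\mathbf T$ is then constant, so $\mathbf T$ has no non-zero eigenvalue. This contradiction proves the theorem. \qed

\section{Radius of convergence and higher $p$-curvature}\label{sec:level}

We return to $X/O$. This section measures the radius by lattices, and describes how lattices behave under Frobenius pullback and restriction to curves. The rings involved interpolate between Berthelot's rings $\mathcal D^{(m)}$ \cite{Ber96}. For $b=1$ the curvature below is, up to a unit, that of \cite{GLQ10}.

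\subsection{Levels}
Let $\Diff^n$ be the sheaf of Grothendieck's differential operators of order $\le n$ on $X/O$. It has the local basis $\partial^{[i]}=\partial^i/i!$, and it acts on every connection. Up to a unit of $\mathbb Z_p$ we have
\begin{equation}\label{eq:dp}
\partial_j^{[cp^m+s]}=\partial_j^{[s]}\,(\partial_j^{[p^m]})^c/c!\qquad(0\le s<p^m).
\end{equation}

\begin{definition}
A \emph{level} is a pair $\ell=(m,b)$ with $m\ge0$ and $0\ne b\in O$, where $b$ divides $p$ if $m>0$. A lattice $\sE$ in a connection $E$ has level $\ell$ if it is stable under $\Diff^{p^m-1}$ and $b\Diff^{p^m}$. We say that $E$ has level $\ell$ if it has such a lattice over a finite extension of $K$. We put
$$\rho(\ell)=\big(|b|\,|p|^{1/(p-1)}\big)^{1/p^m}.$$
\end{definition}

It suffices to give the lattice at the generic point of $X_k$, since it then extends to a reflexive lattice of the same level. Having level $\ell$ passes to subquotients and, by rescaling, to extensions. By \eqref{eq:dp}, the operator $\partial^{[i]}$ has norm $\le\rho(\ell)^{-|i|}$ on $\sE$, so that $R(E)\ge\rho(\ell)$. Conversely, if $R(E)>\rho(\ell)$, then the operators $\partial_j^{[p^i]}$ for $i<m$ and $b\partial_j^{[p^m]}$ are topologically nilpotent. Their monomials, applied to any lattice, generate a lattice of level $\ell$.

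Let $\sE$ have level $\ell$ and rank $r$. By \eqref{eq:dp}, the operator
$$\psi_j=pb^p\,\partial_j^{[p^{m+1}]}$$
is a unit times $(b\partial_j^{[p^m]})^p$, and $b^p\partial^{[i]}$ preserves $\sE$ for all the other multi-indices with $|i|\le p^{m+1}$. Hence the $\psi_j$ are $\Oo_X$-linear modulo $p$. They are the components of a canonical map
$$\psi\colon\sE/p\to\sE/p\otimes\mathrm{Fr}^{(m+1)*}\Omega^1,$$
where $\mathrm{Fr}$ is the absolute Frobenius of $X/p$. Let $H_\ell(E)=(H_{\ell,i})_{1\le i\le r}$ be the coefficients of its characteristic polynomial. Reflexive lattices are locally free in codimension two, so $H_{\ell,i}$ is a global section of $\mathrm{Sym}^i\mathrm{Fr}^{(m+1)*}\Omega^1$ on $X/p$.

From now on we fix $t\in O$ with $t^N=p$ for some $N>pr$, and we only use levels for which $b$ is a power of $t$. The \emph{successor} of $(m,b)$ is $(m,b/t)$ if $b\ne1$, and $(m+1,p)$ if $b=1$.

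\begin{lemma}\label{lem:raise}
Let $E$ have level $\ell=(m,b)$, with successor $\ell^+$.
\begin{enumerate}
\item[(a)] $H_\ell(E)$ is independent of the lattice, and depends only on the semisimplification of $E$.
\item[(b)] If $b\ne1$, then $E$ has level $\ell^+$ if and only if $t^{pi}$ divides $H_{\ell,i}$ for all $i$. In that case $H_{\ell,i}=t^{pi}H_{\ell^+,i}$.
\item[(c)] If $b=1$, then $\ell$ and $\ell^+$ have the same lattices, and the operators $\psi_j$ for $\ell^+$ are the $p$-th powers of those for $\ell$, up to a unit.
\end{enumerate}
\end{lemma}

\begin{proof}
At the generic point of $X_k$, two lattices have bases which differ by a constant diagonal matrix. The matrices of the $\psi_j$ in these bases are conjugate. As characteristic polynomials are multiplicative, (a) follows. Part (c) follows from \eqref{eq:dp}.

In (b), necessity and the formula follow from (a). Conversely, put $D_j=(b/t)\partial_j^{[p^m]}$ and work where $\sE$ is free. Since $t^{pr}$ divides $p$, the Cayley--Hamilton theorem for $\psi_j$ modulo $p$ gives
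$$D_j^{pr}\sE\subset\sum_{i=1}^r\Oo\cdot D_j^{p(r-i)}\sE.$$
Commutation with $D_j$ preserves the ring generated by $\Diff^{p^m-1}$. Therefore
\begin{equation}\label{eq:raise}
\sE^+=\sum_{0\le c_j<pr}\Big(\prod_jD_j^{c_j}\Big)\sE
\end{equation}
is a lattice of level $\ell^+$.
\end{proof}

\subsection{Frobenius pullback}
Part (a) below is the Frobenius descent of Christol and Dwork \cite{CD94}.

\begin{proposition}\label{prop:frob}
\begin{enumerate}
\item[(a)] For $\rho>|\pi|$, the functor $F^*$ is an exact tensor equivalence from connections of radius $\ge\rho$ to connections of radius $\ge\rho^{1/q}$.
\item[(b)] Let $X$ be a curve and $\rho(m,b)>|\pi|$. If $\sE$ is a lattice of level $(m,b)$, then $F^*\sE$ is a lattice of level $(m+a,b)$. Its reduction modulo $\varpi$, together with $\psi$, is the pullback under $F$ of that of $\sE$. The same holds in families.
\end{enumerate}
\end{proposition}

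\begin{proof}
Both statements are local. For (b), note that the Taylor isomorphisms preserve the lattices and reduce to the identity, because $|\pi|<\rho(m,b)$. We choose invertible coordinates $u_j$ and factor the lift $u_j\mapsto u_j^q$ into $a$ maps $u_j\mapsto u_j^p$. Each is a torsor under a power of $\mu_p$.

For $\rho>|p|$, the preimage of a generic polydisc of radius $\rho$ under such a map is a single generic polydisc, of radius $\rho^{1/p}>|p|^{1/(p-1)}$. On a connection of radius $\ge\rho^{1/p}$, Taylor's formula thus defines a descent datum. It is the only one which fixes the solutions on this polydisc. This proves (a).

For (b), write $(u+\epsilon)^p-u^p=\epsilon^p+p\epsilon g$. The Taylor series of $1\otimes e$ is
$$\sum_{i,j}\epsilon^{pi}(\epsilon g)^j\otimes\partial^{[i]}\,p^j\partial^{[j]}e,$$
and $p^j\partial^{[j]}$ preserves $\sE$. The coefficients of $\epsilon^n$ for $n\le p^{m+1}$ show that the pullback has level $(m+1,b)$. In $pb^p$ times the coefficient of $\epsilon^{p^{m+2}}$, only the term with $i=p^{m+1}$ and $j=0$ survives modulo $p$.
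\end{proof}

\subsection{Restriction to a curve}

\begin{proposition}\label{prop:curve}
Let $X$ have relative dimension $\ge2$, and fix $r$ and $m_0$. There is a smooth complete intersection curve $C\subset X$ of genus $\ge2$, defined over the original ring $O$, with the following property. For $m\le m_0$, a connection $E$ of rank $r$ has level $(m,b)$ if and only if $E|_C$ has.
\end{proposition}

\begin{proof}
By \cite{Poo04} there are smooth hypersurface sections $X'\subset X$ of every large degree. It suffices to prove the property for $X'$, and to iterate. For large degree, the lemma of Enriques--Severi--Zariski shows that
$$H^0(X_k,\mathrm{Sym}^i\mathrm{Fr}^{(m+1)*}\Omega^1_{X_k})\to H^0(X'_k,\mathrm{Sym}^i\mathrm{Fr}^{(m+1)*}\Omega^1_{X'_k})$$
is injective for $i\le r$ and $m\le m_0$. By d\'evissage, it is injective modulo every divisor of $p$.

A reflexive lattice is free at the generic point of $X'_k$, which has codimension two. So if $E$ has level $\ell$, then so has $E|_{X'}$, and $H_\ell(E)$ restricts to $H_\ell(E|_{X'})$. If $E|_{X'}$ also has level $\ell^+$, then so has $E$, by Lemma \ref{lem:raise}. Every connection has level $(0,t^n)$ for large $n$, so we conclude by induction.
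\end{proof}

\section{Frobenius on the moduli space of a curve}\label{sec:moduli}

Let $C$, $M$ and $\sP$ be as in Subsection \ref{ss:moduli}. In this section we construct the domain $M_\ell\subset M^{\an}$ of connections of level $\ell$, attach a degree to its subvarieties, and study Frobenius on it. We consider the level $(0,p)$ and its iterated successors. The reduction of $H_\ell$ takes values in the affine space
$$B_m=\bigoplus_{i=1}^rH^0(C_k,(\Omega^1)^{\otimes ip^{m+1}}),$$
in which the $i$-th summand has weight $i$. Let $\bar B_m$ be its weighted projective closure. We fix a sufficiently divisible $w$, so that $\Oo(w)$ is very ample on every $\bar B_m$.

\subsection{The domains $M_\ell$}

\begin{proposition}\label{prop:domain}
For every level $\ell$ there is an open formal subscheme $\fP_\ell$ of an admissible blow-up of the completion of $\sP$, with the following properties.
\begin{enumerate}
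\item[(a)] The $\bar K$-points of its generic fibre $P_\ell$ are the points of $\sP(\bar K)$ whose connection has level $\ell$.
\item[(b)] The family over $P_\ell$ has a lattice of level $\ell$ which is flat over $\fP_\ell$.
\item[(c)] The map $H_\ell\colon\bar P_\ell\to B_m$ is proper.
\end{enumerate}
\end{proposition}

A lattice as in (b) is a perfect complex on $C\times\fP_\ell$. So $\psi$ has a characteristic polynomial, and the coordinates of $H_\ell$ are functions on $\fP_\ell/p$.

\begin{proof}
For $\ell=(0,p)$ take the completion of $\sP$. Then (a) is Langton's theorem, and (c) holds because $H_\ell$ is the $p$-th power of the Hitchin map, up to a scalar. We pass from $\ell$ to $\ell^+$. By Lemma \ref{lem:raise}(c) we may assume $b\neq1$.

Give $t^p$ the weight one. Let $\sI$ be the ideal generated by the monomials of weight $w$ in $t^p$ and in local lifts of the coordinates of $H_\ell$. Since $N>pr$, a change of lifts changes such a monomial by an element of $\varpi\sI$. So $\sI$ is well defined. Let $\fB$ be its blow-up. The monomials define a morphism $H^+$ from the special fibre of $\fB$ to $\bar B_m$, under which $\Oo(w)$ pulls back to the line bundle $\sI$. The exceptional divisor $\Delta$ lies over $H_\ell^{-1}(0)$, so its support is proper over $k$.

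Let $\fB^\circ\subset\fB$ be the open subscheme where $t^{pw}$ generates $\sI$. It is the preimage of $B_m$ under $H^+$ and lies in the support of $\Delta$. So its special fibre is proper over $B_m$. By Lemma \ref{lem:raise}(b), it satisfies (a) for $\ell^+$.

The lattice $\sE$ is locally free on a fibrewise dense open $U\subset C\times\fB^\circ$. On $U$, formula \eqref{eq:raise} gives a lattice $\sE^+$ of level $\ell^+$. Extend it by taking all sections of $\sE[1/p]$ which lie in $\sE^+$ over $U$. This sheaf is coherent. Indeed, $\sE[1/p]$ is locally a summand of a free module, and a function which is integral on $U$ is integral. An admissible blow-up of $\fB^\circ$ makes the strict transform flat \cite[Theorem 4.1]{BL93}. This blow-up is $\fP_{\ell^+}$. On closed points we have $H_{\ell^+}=H^+$, by Lemma \ref{lem:raise}(b), which gives (c).
\end{proof}

Having level $\ell$ depends only on the semisimplification. So $P_\ell$ is saturated for the proper surjection $\sP_K^{\an}\to M^{\an}$, and it is the preimage of a quasi-compact open $M_\ell\subset M^{\an}$. We choose a normal model $\fM_\ell$ of $M_\ell$ which is open in a normalized admissible blow-up of the completion of $\sM_p$. A power of $\Theta$ has a model on $\fM_\ell$ with ample reduction.

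After a further admissible blow-up of $\fP_\ell$, we have a projective morphism $\kappa\colon\fP_\ell\to\fM_\ell$ with $\kappa_*\Oo=\Oo$. Its fibres are connected. So $H_\ell$, composed with a power of the Frobenius of $B_m$, factors through a proper morphism $\bar M_\ell\to B_m$.

\subsection{Degrees}
Fix $d>0$. Let $\Gamma$ be an integral $k$-scheme of dimension $2d$ with a line bundle $\Theta$ and a proper map to $B_m$, whose image $S$ has dimension $\le d$. Let $\bar S\subset\bar B_m$ be the closure of $S$, and let $\Gamma_\eta$ be the fibre over its generic point. We put
$$\deg\Gamma=(\Theta^d\cdot\Gamma_\eta)\,(\Oo(w)^d\cdot\bar S)\quad\text{if }\dim S=d,$$
and $\deg\Gamma=0$ otherwise. We extend this linearly to cycles. It is compatible with proper direct images. Composing with the Frobenius of $B_m$ multiplies it by $p^d$.

Let $Y$ be a reduced closed subspace of $M_\ell$ or of $P_\ell$, of pure dimension $2d$, and let $\bar Y$ be the special fibre of its closure in the model. We call $Y$ \emph{small} if $H_\ell(\bar Y)$ has dimension $\le d$. We then put $\deg_\ell Y=\deg[\bar Y]$, with $\Theta$ pulled back from $\sM_p$. On $\fM_\ell$ we divide by the power of $p^d$ which accounts for the Frobenius factor.

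The number $(\Theta^d\cdot[\bar Y]_\eta)$ is read off from the Euler characteristics of the powers of $\Theta$ at $\eta$. By Subsection \ref{ss:models}, $\deg_\ell Y$ therefore depends neither on the model of $Y$ nor on the model of $\Theta$. If $Y^\flat\subset P_\ell$ is generically finite of degree $c$ over $Y\subset M_\ell$, then $\deg_\ell Y^\flat=c\deg_\ell Y$.

The next proposition is an analogue of the monotonicity underlying Lelong numbers.

\begin{proposition}\label{prop:mono}
Let $Y\subset M_\ell$ be small. Then $Y^+=Y\cap M_{\ell^+}$ is small. If $b\ne1$, then $\deg_{\ell^+}Y^+\le\deg_\ell Y$. If $b=1$, then $\deg_{\ell^+}Y^+=p^d\deg_\ell Y$.
\end{proposition}

\begin{proof}
If $b=1$, then $H_{\ell^+}$ is the composite of $H_\ell$ with Frobenius and a graded linear embedding, and the claim follows.

Let $b\ne1$. We may assume that $Y$ is irreducible, and we may replace it by a subvariety of $P_\ell$ which is generically finite over it. We use the notation of the proof of Proposition \ref{prop:domain}. Write the special fibre of the closure of $Y$ in $\fB$ as a cycle $\Gamma'+\Gamma''$, where $\Gamma'$ collects the components contained in $\Delta$. By \eqref{eq:herbrand}, applied to the structure sheaf of $\Delta$ on this closure, the intersection $\Delta\cdot(\Gamma'+\Gamma'')$ is numerically trivial. Since $\sI=\Oo(-\Delta)$, we get
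\begin{equation}\label{eq:lelong}
A^{2d-e}\cdot\sI^e\cdot\Gamma'=A^{2d-e}\cdot\sI^{e-1}\cdot\Delta\cdot\Gamma''
\end{equation}
for every line bundle $A$ and $1\le e\le2d$.

Let $\Gamma$ be a component of $\Gamma''$, and put $S=H_\ell(\Gamma)$. Then $\Gamma$ maps to the blow-up of $\bar S$ along the ideal of the monomials of weight $w$ on $B_m$. The divisor $\Delta|_\Gamma$ is the pullback of the exceptional divisor $\Delta_S$, which has dimension $<d$. Take $e=d+1$ and $A$ ample. The right side of \eqref{eq:lelong} vanishes. So $H^+(\Gamma')$ has dimension $\le d$, and $Y^+$ is small.

Now take $e=d$ and $A=\Theta$. Since $\Theta$ and $\sI$ are nef, the left side is at least $\deg_{\ell^+}Y^+$. On the right, $\Gamma$ contributes zero unless $\dim S=d$. In that case it contributes $(\Theta^d\cdot\Gamma_\eta)\,\mu$, where $\mu=(-\Delta_S)^{d-1}\cdot\Delta_S$. The bundle $\Oo(w)(-\Delta_S)$ is globally generated, so $\mu\le\Oo(w)^d\cdot\bar S$. Hence the right side is at most $\deg\Gamma''=\deg_\ell Y$.
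\end{proof}

\begin{corollary}\label{cor:small}
Let $Z\subset M$ be as in Theorem \ref{thm:cd}, with $d>0$. Then every irreducible component $Y$ of $Z^{\an}\cap M_\ell$ is small, and $\deg_\ell Y>0$.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:mono}, it suffices to prove smallness for $\ell=(0,p)$. Let $\Gamma$ be a component of the special fibre of the closure of $Z$ in $\sM_p$. A Frobenius power $h'$ of the Hitchin map is defined on the locus $\lambda=\varpi=0$ of $\sM$. Replace $\Theta$ by a high power, and choose a homogeneous section $x$ which does not vanish on $\Gamma$. By Lemma \ref{lem:weights}, the products of $x$ with the monomials of degree $\le n$ in $h'$ lift to homogeneous sections on $\sM$ of weight $O(n)$. By Theorem \ref{thm:cd}(c), their restrictions to the closure of $Z$ span a free $O$-module of rank $O(n^d)$. So the monomials span a space of dimension $O(n^d)$ on $\Gamma$, that is, $\dim h'(\Gamma)\le d$.

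At any level, the image has dimension exactly $d$ by Lemma \ref{lem:nonzero}. Computing the degree with an ample model shows that it is positive.
\end{proof}

\subsection{The Frobenius map}

\begin{proposition}\label{prop:phi}
Let $\ell=(m,b)$ satisfy $\rho(\ell)>|\pi|$, and put $\ell'=(m+a,b)$.
\begin{enumerate}
\item[(a)] The functor $F^*$ induces an open and closed immersion $\varphi\colon M_\ell\to M_{\ell'}$.
\item[(b)] After replacing $\Theta$ by a power, all the bundles $\varphi^{s*}\Theta\otimes\Theta^{-q^s}$ have models on $\fM_\ell$ with trivial reduction.
\item[(c)] $M_{\ell'}$ is covered by finitely many affinoids, each relatively compact in an affinoid of $M_\ell$.
\item[(d)] The fixed point scheme of every $\varphi^s$ is finite and reduced.
\item[(e)] If $Y\subset M_\ell$ is small, then so is $\varphi(Y)$, and $\deg_{\ell'}\varphi(Y)=q^d\deg_\ell Y$.
\end{enumerate}
\end{proposition}

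\begin{proof}
(a) Let $\sE$ be the lattice over $\fP_\ell$. The family $F^*\sE$ defines a morphism $P_\ell\to M_{\ell'}$ which is constant on the fibres of $\kappa$. Since $\kappa$ is proper and $\kappa_*\Oo=\Oo$, it descends to a morphism $\varphi$. This extends to an admissible blow-up of $\fM_\ell$. On closed points of the special fibre we have $H_{\ell'}\circ\varphi=F^*\circ H_\ell$, by Proposition \ref{prop:frob}(b). Here $F^*\colon B_m\to B_{m+a}$ is a graded linear embedding. So $\varphi$ is proper. It is injective by Proposition \ref{prop:frob}(a). In characteristic zero, a proper injective morphism between normal spaces of the same pure dimension is an open and closed immersion.

(b) The line bundle
$$\mathcal L_s=\det R\Gamma(C,F^{s*}\sE\otimes v)^{-1}\otimes\det R\Gamma(C,\sE\otimes v)^{q^s}$$
on $\fP_\ell$ is a model of $\kappa^*(\varphi^{s*}\Theta\otimes\Theta^{-q^s})$. Its reduction is trivial, by \eqref{eq:v} and the projection formula. So a power of $\mathcal L_s$, with exponent independent of $s$, has the form $\exp(p^2\eta)$ with $\eta\in H^1(\fP_\ell,\Oo)$.

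Let $T$ be an infinitesimal fibre of $P_\ell\to M_\ell$. It is a projective $K$-scheme on which $\mathcal L_s$ is trivial. The map $c\mapsto\exp(cp^2\eta)|_T$ from the closed unit disc to $\mathrm{Pic}_T$ vanishes on $\mathbb Z$, so it is constant. Hence $\eta|_T=0$. By the theorem on formal functions, the image of $\eta$ in the coherent sheaf $R^1\kappa_*\Oo$ is torsion. So a multiple of $\eta$, by a power of $p$ independent of $s$, comes from $H^1(\fM_\ell,\Oo)$. Exponentiating gives the model.

(c) By Lemma \ref{lem:raise}, $M_{\ell'}$ lies in the tube of $H_\ell^{-1}(0)\subset\bar M_\ell$. This subscheme is proper, so it is closed in a projective compactification of $\fM_\ell$. Its tube is thus open in the Berkovich space of a projective variety, and has no boundary. As $M_{\ell'}$ is compact, (c) follows.

(d) Let $E$ be a semisimple connection fixed by $\varphi^s$. We must show that $1$ is not an eigenvalue on the cotangent space of $M$ at $E$. We may replace $s$ by a multiple. So we assume that $F^s$ fixes each simple summand of $E$ and the reduction of a section $c$ of $C$. By \cite[Theorem 4.2.2]{Abe18}, an irreducible $F$-isocrystal on a curve is pure of weight zero after a constant twist. We choose a Frobenius structure of weight zero on $E$. Then $H^1_{dR}(C_K,\End E)$ is pure of weight one, by \cite{Ked06} and Poincar\'e duality.

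Let $M^\square$ be the scheme of connections framed at $c$, and let $y\in M^\square$ lie above $E$. Frobenius pullback, followed by a constant change of frame, defines an endomorphism of the analytic germ $(M^\square,y)$ which lifts $\varphi^s$. It has weight zero on the tangent space of the orbit of $y$, which is a quotient of $\End(E_c)$. It has weight one on the normal space $H^1_{dR}(C_K,\End E)$. Let $\mathfrak m\supset J$ be the ideals of $y$ and of its orbit in $\hat\Oo_{M^\square,y}$. Then all eigenvalues on $J/\mathfrak m^iJ$ have positive weight. By Luna's slice theorem, the maximal ideal $\mathfrak n$ of $\hat\Oo_{M,E}$ embeds in $J$. By Chevalley's lemma, $\mathfrak n\cap\mathfrak m^iJ\subset\mathfrak n^2$ for large $i$. So the eigenvalues on $\mathfrak n/\mathfrak n^2$ have positive weight.

(e) This follows from (a), (b) and the identity $H_{\ell'}\circ\varphi=F^*\circ H_\ell$.
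\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Only the implication (a)$\Rightarrow$(c) needs an argument. We write $\tilde Z$ for the given component and $2d$ for its dimension. Replacing $X$ by $X\times\Pb^2$, we may assume that it has relative dimension $\ge2$. Fix an embedding $G\subset GL_r$. Taking $N$ large, we find a level $\ell=(m,b)$ with $\rho(\ell)>|\pi|$ such that $\tilde Z$ has a point of level $\ell$. Put $\ell'=(m+a,b)$, and choose $C$ as in Proposition \ref{prop:curve} with $m_0=m+a$. We enlarge $K$ so that all components of $\MdR(X_{\bar K},G)$ are defined over it.

Let $\nu\colon\MdR(X_K,G)\to M$ be the finite map of (M1). It commutes with $F^*$. Let $M'\subset M$ be the union of the images of the components of dimension $2d$.

\begin{lemma}\label{lem:inv}
A point $x\in M_\ell$ lies in $M'$ if and only if $\varphi(x)$ does.
\end{lemma}

\begin{proof}
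Let $E$ be a semisimple $G$-connection on $X$ of radius $>|\pi|$. By Luna's slice theorem, the completed local ring of $\MdR$ at $E$ is the ring of functorial, isomorphism-invariant functions on the Artinian deformations of $E$. In any representation such a deformation is an iterated extension of copies of $E$, so it has the same radius. By Proposition \ref{prop:frob}(a), the completed local rings at $E$ and at $F^*E$ are isomorphic. In particular, $E$ lies on a component of dimension $2d$ if and only if $F^*E$ does.

Suppose $x=\nu(E)$ with $E$ on such a component. Then $E$ has level $\ell$ by Proposition \ref{prop:curve}, and $\varphi(x)=\nu(F^*E)$ lies in $M'$. Conversely, suppose $\varphi(x)=\nu(E')$ with $E'$ on such a component. Then $E'$ has level $\ell'$, so $E'=F^*E$ with $R(E)\ge\rho(\ell)$. Proposition \ref{prop:frob}(a) on $C$ gives $x=\nu(E)$.
\end{proof}

Let $\mathcal C$ be the finite set of irreducible components of $M'^{\an}\cap M_\ell$. By Lemma \ref{lem:inv} and Proposition \ref{prop:phi}(a), the spaces $\varphi(Y)$ with $Y\in\mathcal C$ are distinct irreducible components of $M'^{\an}\cap M_{\ell'}$. Each lies in a unique element $\sigma(Y)$ of $\mathcal C$.

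\begin{lemma}\label{lem:perm}
The map $\sigma\colon\mathcal C\to\mathcal C$ is a permutation.
\end{lemma}

\begin{proof}
For $d=0$ this follows from the injectivity of $\varphi$. Let $d>0$. On the way from $\ell$ to $\ell'$, the index $m$ increases $a$ times. For $Y'\in\mathcal C$, Propositions \ref{prop:phi}(e) and \ref{prop:mono} therefore give
$$q^d\sum_{\sigma(Y)=Y'}\deg_\ell Y\ \le\ \deg_{\ell'}(Y'\cap M_{\ell'})\ \le\ q^d\deg_\ell Y'.$$
Summing over the image of $\sigma$, we obtain
$$\sum_{Y\in\mathcal C}\deg_\ell Y\le\sum_{Y'\in\sigma(\mathcal C)}\deg_\ell Y'.$$
All degrees are positive, by Corollary \ref{cor:small}. So $\sigma$ is surjective.
\end{proof}

Put $Z=\nu(\tilde Z)$. By the choice of $\ell$, there is a component $Y\in\mathcal C$ contained in $Z^{\an}$. By Lemma \ref{lem:perm}, some iterate $\varphi^f$ maps $Y$ to itself. If $d=0$, then $Z$ is a periodic point. If $d>0$, we apply Theorem \ref{thm:dyn} to $\varphi^f$, to $q^f$, and to the closure of $Y$ in $\fM_\ell$. For a suitable power of $\Theta$, its hypotheses hold by Theorem \ref{thm:cd}, Corollary \ref{cor:small} and Proposition \ref{prop:phi}(b)--(d). In both cases the periodic points of $\varphi$ are Zariski dense in $Z$. Their preimages are then dense in $\tilde Z$.

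Finally, let $x$ be fixed by $\varphi^s$. The fibre $\nu^{-1}(x)$ is finite, and its points have level $\ell$ by Proposition \ref{prop:curve}. The map $(F^*)^s$ sends it injectively to itself. So all its points are $F$-isocrystals. \qed

\section{Concluding observations}

\subsection{Components without $F$-isocrystals}\label{ss:ex}
Let $X/W(k)$ be the canonical lift of an ordinary elliptic curve. After enlarging $k$, the lifted Frobenius isogeny onto $X$ is a $\mu_p$-torsor. Locally it is given by $y^p=u$, where $u$ is a unit with $du\ne0$ modulo $p$. Its generic fibre defines an isolated point of $\MdR(X_{\bar K},\mu_p)$, with local solution $u^{1/p}$. The radius is $|p|^{p/(p-1)}<|p|$. So condition (a) of Theorem \ref{thm:main} can fail at any prime, even for a rigid connection.

\subsection{Stable subvarieties}
The theorem does not extend from components to all subvarieties stable under Frobenius. On the same curve, let $\omega$ be an invariant differential. The lift of $F$ multiplies $\omega$ by a non-unit. So $F^*$ preserves the line of connections $(\Oo,d+c\,\omega)$ wherever it is defined, and $c=0$ is the only periodic point on this line.

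\subsection{Varieties which do not lift}
Our proof uses the generic fibre of $X$ through Theorem \ref{thm:cd}. It gives density for the algebraic Zariski topology only. We have not settled the following question.

\begin{question}
Let $X_0$ be a smooth projective variety over a finite field, not assumed to lift. Let $C$ be a lift of a sufficiently ample curve in $X_0$. Does every closed analytic subset of $M_\ell$ which contains the restrictions of all $F$-isocrystals of rank $r$ on $X_0$ also contain the restrictions of all convergent isocrystals of rank $r$ on $X_0$?
\end{question}

\end{document}
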